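\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{On stable non-uniqueness and non-computability of equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally constant rational potential on a one-dimensional full shift has a unique equilibrium state, and this state is computable. We show that in dimension two both properties can fail stably. We construct a finite alphabet and a non-empty open set of nearest-neighbour interactions on $\Z^2$, without hard constraints, each of which has continuum many ergodic equilibrium states and no computable one. Thus the Gibbs phase rule fails in the space of nearest-neighbour interactions, and non-computability can survive both thermal noise and arbitrary small changes of the coupling constants. The same holds for every fixed range. The model computes the differences between the free energies of its own phases, as functions of the couplings, and cancels them.
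\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the phase rule of Gibbs, pure phases coexist only when the parameters of a system are tuned: two phases along a hypersurface, three in codimension two, and so on. For lattice systems the pure phases are the ergodic equilibrium states, and the weakest form of the rule says that interactions with a unique equilibrium state are dense. This follows from convexity of the pressure in the usual Banach spaces of interactions of unbounded range \cite{GM67,Is79,Ru78}. Pirogov and Sinai \cite{PS75} proved the full rule at low temperature for finitely many periodic ground states satisfying the Peierls condition, in families of perturbations that split them.

A concrete model, however, has finitely many couplings. In the space of nearest-neighbour interactions, convexity gives only that, for almost every interaction, all equilibrium states agree on pairs of neighbouring spins.

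\medskip
\noindent\textbf{Computable Analysis and equilibrium states.}
\smallskip

Binder, He, Li, and Zhang \cite{BHLZ} proved that the equilibrium state of a computable, open, topologically exact, distance-expanding map and a computable H\"older potential is computable. They also showed that non-computability can be used to detect non-uniqueness. Building on \cite{GHR11}, they gave systems all of whose equilibrium states are non-computable. In those examples the dynamics has no computable invariant measure at all, so the potential plays no role. Braverman, Grigo, and Rojas \cite{BGR12} showed that, in finite-dimensional systems, adding noise typically makes invariant measures computable. One would therefore like to know whether the variational principle itself can produce non-computability, and whether this can happen stably.

Prescribed sets of equilibrium states can be realized by specially chosen potentials of infinite range \cite{IP84,CKQ25}; see \cite{He26} for an effective version. Computability at zero temperature is studied in \cite{GST23,GH26}. The closest precedent at positive temperature is the reliable cellular automaton of G\'acs \cite{Ga01}, whose space-time measures give a planar finite-range model with uncountably many extremal Gibbs states; see also \cite{MT26}. There the free energies of the phases coincide because transition probabilities sum to one, an identity which a general perturbation of the interaction destroys. We know of no earlier open set of interactions of fixed range with more than one equilibrium state.

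\medskip
\noindent\textbf{Statement of main results.}
\smallskip

Fix a finite family $\cF$ of finite subsets of $\Z^2$ that contains the two edges $\{0,(1,0)\}$ and $\{0,(0,1)\}$. For a finite alphabet $A$, let $\cV(A)\cong\R^n$ be the space of families $J=(J_F)_{F\in\cF}$ of functions $J_F\colon A^F\to\R$. The potential of $J$ on the full shift $A^{\Z^2}$ is
\[
\varphi_J(\omega)=\sum_{F\in\cF}J_F(\omega|_F).
\]
The temperature is absorbed in $J$. When $\cF$ consists of the two edges, $\cV(A)$ is the space of all translation-invariant nearest-neighbour interactions. The equilibrium states of $\varphi_J$ are its translation-invariant Gibbs measures.

\begin{thmx}\label{A}
There exist a finite alphabet $A$ and a non-empty open set $U\subseteq\cV(A)$ such that $\varphi_J$ has continuum many ergodic equilibrium states for every $J\in U$.
\end{thmx}

\begin{thmx}\label{B}
One can choose $A$ and $U$ in Theorem~\ref{A} so that, for every $J\in U$, no equilibrium state of $\varphi_J$ is computable. Moreover, for Lebesgue almost every $J\in U$, no equilibrium state of $\varphi_J$ is computable from an oracle for $J$.
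\end{thmx}

Both theorems are false on $\Z$, where these potentials have a unique equilibrium state, a Markov measure computable from $J$. By generic uniqueness, one also cannot take $U$ open in the space of all continuous potentials. Our alphabet is very large. We do not classify the equilibrium states, and we make no claim about Gibbs measures that are not translation-invariant.

\medskip
\noindent\textbf{Strategy of the proofs.}
\smallskip

Both results follow from a more precise statement. A set $\Pi\subseteq\{0,1\}^{\N}$ is \emph{effectively closed} if it consists of the sequences with no prefix in some computably enumerable list of words.

\begin{theorem}\label{main}
For each non-empty effectively closed set $\Pi$, there exist a finite alphabet $A$, a non-empty open set $U\subseteq\cV(A)$, and a Borel map $\pi\colon A^{\Z^2}\to\{0,1\}^{\N}$ such that the following hold for every $J\in U$.
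\begin{enumerate}
\item[(i)] For every equilibrium state $\mu$ of $\varphi_J$, the measure $\pi_*\mu$ is supported on $\Pi$ and is computable from $\mu$.
\item[(ii)] For every $z\in\Pi$, some ergodic equilibrium state $\mu$ of $\varphi_J$ satisfies $\pi_*\mu=\delta_z$.
\end{enumerate}
\end{theorem}

We start from a self-simulating tile set in which holes can be repaired, following Durand, Romashchenko, and Shen \cite{DRS12}. Its large blocks are labelled by prefixes of points of $\Pi$. We arrange that the sum of any local function over a large block depends only on the label, and not on the computation inside the block. This is a relative of the strict boundary property of Mi\k{e}kisz \cite{Mi26}. Thermal errors are grouped into islands as in \cite{Ga01,DRS12} and summed out scale by scale, in the spirit of \cite{BK88}.

The main difficulty is that different labels acquire different free energies. These differences must be cancelled exactly, for all $J$ in an open set. A block does not know $J$, but it can compute the differences as analytic functions of $J$ by truncating a cluster expansion (compare \cite{HPR20}). It also contains freely fluctuating bits, called coins, whose biases depend on $J$. By giving each outcome of the coins a suitable multiplicity, the block adds a prescribed function of the biases to its free energy. This is a thermodynamic use of the Bernoulli factories of \cite{KO94,NP05}. If a difference turns out not to be a function of the existing biases, it is made into a new coin. This can happen at most $\dim\cV(A)$ times, which is where finite dimensionality enters.

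\medskip
\noindent\textbf{Structure of the paper.}
\smallskip

Section~\ref{s:pre} collects preliminaries. Section~\ref{s:tiles} constructs the tiles, and Section~\ref{s:islands} treats their errors. Section~\ref{s:rg} defines and computes the free energies of blocks. Section~\ref{s:tune} cancels their differences. The theorems are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:pre}

Distances in $\Z^2$ and $\C^n$ are taken in the maximum norm, and $B(v,r)$ is a closed ball. For $K\subseteq\R^s$, we write $K^\sigma$ for its open $\sigma$-neighbourhood in $\C^s$. The letters $c,c_0,c_1$ denote absolute constants.

\subsection{Thermodynamic formalism}
Let $T^v$ be the shifts of $A^{\Z^2}$. The pressure $P(\varphi)$ is the maximum of $h(\mu)+\int\varphi\,d\mu$ over invariant probability measures, and the maximizers are the \emph{equilibrium states}. Entropy is upper semicontinuous, and almost every ergodic component of an equilibrium state is an equilibrium state. A measure is \emph{computable} if an algorithm approximates the measure of any cylinder to any precision.

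We identify configurations on a torus $\Lambda=(\Z/L\Z)^2$ with periodic configurations. For locally constant $\varphi$, the \emph{weight} of $\omega\in A^\Lambda$ is $\exp\sum_{v\in\Lambda}\varphi(T^v\omega)$. Let $Z(Y)$ be the total weight of $Y\subseteq A^\Lambda$. We use two standard facts from the proof of the variational principle (see \cite{Ru78}).
\begin{enumerate}
\item[(P1)] $P(\varphi)=\lim_{L\to\infty}|\Lambda|^{-1}\log Z(A^\Lambda)$.
\item[(P2)] Normalize the weights on non-empty sets $Y_\Lambda$ and average over shifts. Every limit $\mu$ along growing tori satisfies $h(\mu)+\int\varphi\,d\mu\ge\liminf|\Lambda|^{-1}\log Z(Y_\Lambda)$.
\end{enumerate}

\subsection{Cluster expansion}
A \emph{grid of mesh $b$} is a translate of the standard partition of $\Z^2$, or of a torus, into $b\times b$ squares. An \emph{animal} $S$ is a finite non-empty set of squares of a grid that is connected when touching squares are regarded as adjacent. We identify $S$ with its union and write $|S|$ for its number of squares. At most $c^s$ animals with $s$ squares contain a given square.

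\begin{lemma}\label{KP}
Let complex weights on the animals of a grid satisfy $|z(S)|\le\eta e^{-t|S|}$, with $\eta\le1$ and $t\ge c_0$. For a finite set $V$ of squares, let $\mathcal Z(V)$ be the sum of $\prod z(S)$ over families of pairwise non-touching animals in $V$. Then
\[
\mathcal Z(V)=\exp\sum_{S\subseteq V}\psi(S),\qquad |\psi(S)|\le\eta e^{-(t-c_0)|S|},
\]
where the sum is over animals. Each $\psi(S)$ is a holomorphic function of the weights of the animals in $S$, and is real when they are real.
\end{lemma}

For $\eta=1$ this is the theorem of Koteck\'y and Preiss \cite{KP86}, with clusters grouped by their union. The factor $\eta$ comes from the Schwarz lemma.

\subsection{Approximation by coin tossing}
For $v\in\{0,\dots,N\}^s$, put
\[
B^N_v(y)=\prod_{i=1}^s\binom N{v_i}y_i^{v_i}(1-y_i)^{N-v_i}.
\]

\begin{lemma}\label{approx}
Let $K\subseteq[1/4,3/4]^s$ be a rational cube, $\sigma\le1/100$ a positive rational, and $\lambda\in\N$. Let $f$ be holomorphic on $K^\sigma$ and real at real points, with $|f|\le1/20$. There are $N,N'\le(s\lambda/\sigma)^c$ and positive integers $m(v)\le2^{N'+1}$ such that $R=2^{-N'}\sum_vm(v)B^N_v$ satisfies
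\[
|R-1-f|\le2^{-\lambda}\quad\text{on }K^{\sigma'},\qquad\sigma'=\sigma/(cs^2\lambda).
\]
For fixed $s$, these integers can be computed in time polynomial in $\lambda/\sigma$ from values of $f$ on $K^{3\sigma/4}$ known to precision $e^{-O(\lambda)}$.
\end{lemma}

\begin{proof}
Let $N_1$ be a large constant multiple of $\lceil s^2\lambda/\sigma^2\rceil$. Let $t_v$ be the Taylor polynomial of $f$ of degree $\lambda-1$ at $v/N_1$ if this point lies in $K^{\sigma/2}$, and let $t_v=0$ otherwise. Put $p=\sum_vB_v^{N_1}t_v$ and $\Delta=4|y-v/N_1|/\sigma$. Cauchy estimates along complex lines give
\[
|t_v(y)|\le\tfrac1{10}\max(1,\Delta^\lambda)\ \text{ for all }y,\qquad
|f(y)-t_v(y)|\le\tfrac3{20}\Delta^\lambda\ \text{ for }y\in K^{\sigma/4}.
\]
For $y\in[0,1]^s$, Hoeffding's inequality gives $\sum_vB_v^{N_1}(y)\Delta^\lambda\le4^{-\lambda}$. Hence $|p|\le1/5$ on $[0,1]^s$.

For $y\in K^{\sigma'}$, we have $|y_i|+|1-y_i|=1+O(\sigma'^2)$. Thus $|B_v^{N_1}(y)|\le2B_v^{N_1}(y^*)$, where $y_i^*=|y_i|/(|y_i|+|1-y_i|)=y_i+O(\sigma')$. It follows that $|p-f|\le\frac3{10}2^{-\lambda}$ on $K^{\sigma'}$.

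The degree of $p$ in each variable is at most $D=N_1+\lambda$. The Bernstein operator $g\mapsto\sum_vg(v/N)B^N_v$ preserves the space of such polynomials. By Markov's inequality, its distance from the identity on that space is at most $sD^4/(2N)$ in the supremum norm on $[0,1]^s$. For $N=sD^4$, a Neumann series therefore gives $p=\sum_vp_vB^N_v$ with $|p_v|\le2/5$. Take $N'=\lambda+sN+4$ and round $2^{N'}(1+p_v)$ to an integer.

Finally, the Taylor coefficients can be obtained from Cauchy's formula on polydiscs of radius $\sigma/4$, with $O(\lambda)$ nodes in each coordinate. The estimates above leave room for the resulting errors. The rest is rational linear algebra.
\end{proof}

\subsection{Parameters}
Let $Q$ be a power of $2$ that is large in terms of $\cF$. Put $\alpha=1/(4\log_2Q)$, choose a small rational $\varepsilon<\alpha/10$, and then a large integer $n_0$. For $k\ge0$, set
\[
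M_k=2^{\lceil n_0(1+\varepsilon)^k\rceil},\quad N_k=M_k^2,\quad q_k=\lfloor M_k^\varepsilon\rfloor,\quad L_k=N_0\cdots N_{k-1}.
\]
From now on, $C$ denotes constants that depend only on these choices. We have
\begin{equation}\label{growth}
L_k^{\varepsilon/4}\le M_k\le CL_k^{\varepsilon/2},\qquad M_{k+1}\le M_k^{1+2\varepsilon}.
\end{equation}
Each $C$ below is bounded by an explicit tower of exponentials in $n_0$ of fixed height, so algorithms may use it. Let $\kappa$ be a tower of $2$'s of height $n_0$, and let $\beta=\kappa^2$. Then $\kappa$ is as large as we wish compared with all the constants $C$.

\section{A hierarchy of tile sets}\label{s:tiles}

\subsection{Schemes and tiles}
A \emph{scheme} specifies, for each $k\ge0$, a finite set $\Theta_k$ of \emph{types} with a default element $o_k$. For $k\ge1$, a \emph{$k$-register} is a string of $q_k$ bits. In a fixed encoding, it represents a \emph{bulk type} in $\Theta_{k-1}$, a \emph{special list} of at most $q_k$ elements of $\Theta_{k-1}$, and an integer called the \emph{filler}. Malformed entries are read as $o_{k-1}$.

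For each $\tau\in\Theta_k$, $k\ge1$, the scheme also specifies a non-empty set $\cR_k(\tau)$ of registers with a common bulk type, and a distinguished element $\rho_\tau\in\cR_k(\tau)$. This set is a singleton unless $10\mid k$. All the data of level $k$ must be decidable, given $n_0$ and $k$, in time $q_k^c$. Our scheme is defined in Section~\ref{s:tune}.

A \emph{position} of level $k$ is a point of $(\Z/N_k\Z)^2$, identified with $[0,N_k)^2$. Divide this square into $M_k\times M_k$ \emph{cells} of side $M_k$. The \emph{rim} consists of the positions with a coordinate in $\{0,1,N_k-2,N_k-1\}$. The positions in the cell $(3M_k/4,3M_k/4)$ are \emph{special}. All others are \emph{bulk} positions.

For each cell $\mathbf c$ and $(k+1)$-register $\rho$, we shall choose a relation $R_k(\mathbf c,\rho)\subseteq\{0,1\}^4$, with one bit for each side. For cells that meet the rim, it will not depend on $\rho$. A \emph{tile of level $k$} is a triple $(p,\rho,\xi)$ in which
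\begin{itemize}
\item $p$ is a position, lying in a cell $\mathbf c$;
\item $\rho$ is empty if $p$ is on the rim, and is an arbitrary $(k+1)$-register otherwise;
\item $\xi\in R_k(\mathbf c,\rho)$.
\end{itemize}
The \emph{type} of the tile is $o_k$ on the rim and the bulk type of $\rho$ at bulk positions. At special positions it is the corresponding entry of the special list of $\rho$, padded with $o_k$.

Two neighbouring tiles \emph{match} if their positions differ by the corresponding unit vector, their registers agree when both are non-empty, and their vectors $\xi$ agree. If their positions lie in different cells, the last condition is imposed only on the bits of the common side. Equivalently, they give the common side the same \emph{colour}, which has three parts:
\begin{itemize}
\item the \emph{code} of the position $p$ of the left or lower tile, namely the parity of $p_1+p_2$ followed by the binary digits of $p$, each added to this parity modulo $2$;
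\item the register if both positions are off the rim, and zeros otherwise;
\item the \emph{data part}, which is $\xi$ inside a cell and is the shared bit, repeated four times, between cells.
\end{itemize}

A \emph{macro-tile} is a matching $N_k\times N_k$ array of tiles of level $k$ whose lower left position is $0$. It amounts to one register $\rho$ and one \emph{value} $\xi\in R_k(\mathbf c,\rho)$ for each cell, with equal bits on common sides. The \emph{kind} of a cell consists of its relation and the set of sides of the macro-tile that it touches. The \emph{local data} of a tile $(p,\rho,\xi)$ are $\rho$, $\xi$, the kind of its cell, and the offset of $p$ in that cell.

\begin{prop}\label{layout}
The relations $R_k$ can be chosen so that the following hold for all $k$.
\begin{enumerate}
\item[(i)] Macro-tiles correspond bijectively to pairs $(t,\rho)$, where $t=(p',\rho',\xi')$ is a tile of level $k+1$, and the register $\rho$ of the macro-tile lies in $\cR_{k+1}(\operatorname{type}t)$. The values along a side are determined by the colour of $t$ there. Two macro-tiles match exactly when their tiles do. The corner cells and the special cell have the relation $\{0000\}$.
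\item[(ii)] Given $\rho,p',\rho'$, the number of cells of each kind and value does not depend on $\xi'$.
\item[(iii)] Fix a window of $3\times3$ cells centred in the macro-tile, which may overlap matching neighbours. The values in it are a function of $\rho$ and of one of the following:
\begin{enumerate}
\item[(a)] the pair $(p',\rho')$;
\item[(b)] the local data of $t$;
\item[(c)] the data part of one side of $t$, together with one binary digit of the cell coordinates of $p'$ added to the parity of $p'$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Relations on four bits can express wires, bends, crossings, fan-outs, constants, free bits, and Boolean gates. Hence we can draw circuits in the array of cells. Unused cells get the relation $\{0000\}$. The drawing has three parts.

\emph{The processor.} In the lower left quadrant, draw the space-time diagram of a universal machine that runs for $M_k^{1/2}$ steps and must accept. Its input consists of a hard-wired program, the hard-wired numbers $n_0$ and $k$, and free bits for $p',\rho',\rho$. The bits for $\rho$ are tied to the register through relations that depend on it.

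The program checks that $(p',\rho')$ is well formed and that $\rho$ belongs to $\cR_{k+1}$ of the resulting type. It outputs the first two parts of the four colours. It also outputs an \emph{instruction} of bounded length: the relation of the cell of $p'$, and the set of sides of that cell which $p'$ touches.

\emph{The core.} Let $\Sigma$ be the set of pairs consisting of an instruction and a vector $\xi'$ in its relation. Encode such a pair by the instruction followed by the four data parts, where each data bit $x$ is written as $x,1-x,1-x,x$. Fix a cyclic permutation of $\Sigma$. Draw a rectangular circuit with exactly one solution for each element of $\Sigma$, displaying that element on its left side and its successor on its right side.

Put a chain of $|\Sigma|$ copies of this circuit at the centre of the array, ending in free bits. Every solution of the chain uses each solution of the circuit exactly once. Therefore the chain and its end satisfy (ii).

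\emph{The wires.} Join the instruction output of the processor to the left end of the chain. From that end, lead each data bit to the middle of its side of the array along a \emph{cable} of four adjacent parallel wires carrying $x,1-x,1-x,x$. The core and the cables lie in a central cross of bounded width.

The four wires of a cable have the same bends and crossings, and each meets one boundary cell. The lengths of their corresponding straight pieces form an arithmetic progression. So for every kind of cell the wires carrying $x$ contribute as much as those carrying $1-x$. Nothing outside the core and the cables depends on $\xi'$, and (ii) follows.

Lead the other bits of the colours to fixed places on the sides, chosen identically on opposite sides. The wires to the left and bottom sides stay in the lower left quadrant. Those to the right and top sides, which carry the code of $p'$ itself and the register parts, cut an arm of the cross at right angles. They do so far from the centre and at least ten cells apart. Apart from these and the instruction wires, nothing comes within ten cells of the cross. All wires are straight near the boundary. This gives (i) and (iii).

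The drawing consists of periodic pieces, the hard-wired input, and $O(q_{k+2})$ wires with boundedly many bends. So $R_k(\mathbf c,\rho)$ can be computed from the text of the program in time polynomial in $q_{k+2}$, without running the program. By the recursion theorem, used as in \cite[Sections 2 and 5]{DRS12}, there is a program that performs the tasks above with access to its own text. The algorithm of the scheme may use this text too. The running time is at most $q_{k+3}^c$, which is less than $M_k^{1/2}$ for small $\varepsilon$ and large $n_0$.
\end{proof}

\subsection{Blocks}
Let $A$ be the set of tiles of level $0$. A \emph{$0$-block} of a configuration is a site with its tile. A \emph{$(k+1)$-block} is an array of $k$-blocks, its \emph{children}, whose tiles form a macro-tile. Thus a $k$-block has side $L_k$, a tile of level $k$, a type $\tau$, and, for $k\ge1$, a register in $\cR_k(\tau)$. Two $k$-blocks that overlap coincide, by induction on $k$, because a child knows its position.

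A block is \emph{canonical} if it and all its descendants have the distinguished registers of their types. Each tile has exactly one canonical block.

A site is an \emph{error} of $\omega$ if its tile does not match its right or its upper neighbour. Let $E(\omega)$ be the set of errors. Proposition~\ref{layout}(i) and induction give:
\begin{equation}\label{recog}
\begin{gathered}
\text{for each error-free rectangle there is a grid of mesh $L_k$}\\
\text{whose squares inside the rectangle are matching $k$-blocks.}
\end{gathered}
\end{equation}

\begin{lemma}\label{balance}
Let $f(\omega)$ depend only on $\omega|_{B(0,L_m)}$, and let $k\ge m+3$. If $B$ is the centre of a matching $3\times3$ array of canonical $k$-blocks, then $\sum_{v\in B}f(T^v\omega)$ depends only on the type of $B$.
\end{lemma}

\begin{proof}
The type of a canonical block determines the types of its descendants, so we may take $k=m+3$.

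The sum over an $m$-block is a function of a $3\times3$ array of tiles of level $m$. Consider an $(m+1)$-block with tile $t=(p',\rho',\xi')$. The tiles of level $m$ just outside it lie on rims and have no register. Hence the sum over this block is a sum of functions, each depending on the type of $t$ and on one of (a), (b), (c) in Proposition~\ref{layout}.

Now sum over the children of an $(m+2)$-block with register $\rho'$. The functions of form (a), and all contributions of the special cell, add up to a function of $\rho'$. Outside the special cell, the type of a tile is determined by its local data. So the functions of form (b), summed over a cell, give a function of $\rho'$ and of the kind and value of the cell.

The same is true for form (c). Indeed, cut the cell into aligned $2\times2$ squares, and cut each of them into two dominoes parallel to the side in question. On a domino the type and the data part are constant, while the remaining bit takes both values.

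By Proposition~\ref{layout}(ii), the sum over an $(m+2)$-block with tile $(p'',\rho'',\xi'')$ therefore depends only on $(p'',\rho'')$. Summing over $p''$ leaves a function of the register of $B$, which is determined by its type.
\end{proof}

\section{Islands of errors}\label{s:islands}

The \emph{scales of level $k$} are the numbers $L_kQ^j$ with $j\ge1$ and $Q^{j+1}\le M_k$. List all scales as $\ell_0<\ell_1<\cdots$. Counting them and using \eqref{growth}, we get
\begin{equation}\label{scales}
2^{i+1}\ge\ell_i^\alpha,\qquad Q\le\ell_{i+1}/\ell_i\le C\ell_i^\varepsilon.
\end{equation}
Link two points of a set $E\subseteq\Z^2$ if their distance is at most $100\ell_i$. An \emph{$i$-island} is a component of diameter at most $\ell_i$. The set $E$ is \emph{$i$-clean} if it has no $j$-islands for $j<i$.

\begin{lemma}\label{mass}
Let $E$ be $i$-clean and $j\le i$. Every point of $E$ has at least $2^j$ points of $E$ within distance $\ell_j/4$. Hence $E$ meets at most $9|E|2^{-j}$ squares of a grid of mesh $\ell_j$.
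\end{lemma}

\begin{proof}
Use induction on $j$. If $j<i$, the component of $v\in E$ at scale $\ell_j$ contains a point $v'$ with $\ell_j/2<|v-v'|\le101\ell_j$. The balls of radius $\ell_j/4$ around $v$ and $v'$ are disjoint and lie in $B(v,\ell_{j+1}/4)$.
\end{proof}

In the rest of this section, $\ell=\ell_i$ has level $k$. Let $\Omega_i$ be the set of configurations whose error set is $i$-clean and whose blocks of level at most $k$ are all canonical. Thus $\Omega_0=A^{\Z^2}$.

\begin{lemma}\label{repair}
Let $\omega\in\Omega_i$, and let $\gamma$ be an $i$-island of $E(\omega)$ with lexicographically first point $v$. There is a unique $\eta\in\Omega_i$ that agrees with $\omega$ outside $B(v,4\ell)$ and has $E(\eta)=E(\omega)\setminus\gamma$. Its restriction to $B(v,4\ell)$ depends only on $\omega|_{B(v,20\ell)}$.
\end{lemma}

\begin{proof}
Cover the error-free annulus $2\ell\le|u-v|\le20\ell$ by four overlapping rectangles and apply \eqref{recog}. The four grids agree, since overlapping blocks coincide. Let $V$ be the union of the grid squares in $B(v,10\ell)$, and call those that meet $B(v,3\ell)$ the hole. Outside the hole, $V$ carries matching tiles of level $k$. Their positions extend uniquely to the hole.

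The side of $V$ is less than $M_k$ tiles. So each cell, and the part of each macro-tile off its rim, either misses $V$ or meets it in a rectangle containing a corner of $V$. This rectangle remains non-empty and connected when the hole is removed. Hence values and registers extend uniquely. Every relation, and every constraint between adjacent cells meeting $V$, already holds at some tiles on the boundary of $V$. The extension is therefore a matching array of tiles. Replace them by their canonical blocks. By \eqref{recog}, any $\eta$ as in the statement arises in this way.
\end{proof}

We call the passage from $\eta$ to $\omega$ an \emph{insertion} at $v$ and denote it also by $\gamma$. By Lemma~\ref{mass}, $|\gamma|\ge2^i$.

The \emph{island step} $i$ repairs all $i$-islands simultaneously. The preimages of a configuration $\eta$ in its image are the configurations $\eta^\Gamma$, where $\Gamma$ is a family of insertions into $\eta$ whose islands are more than $100\ell$ apart.

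Just before the first island step of each level $k\in\{10,20,\dots\}$, we perform a \emph{register step}. It replaces each $k$-block by the canonical block with the same tile. This changes neither the mismatches nor the children on the rim. At other levels, a block with canonical children is already canonical.

Performing all steps that precede the island step $i$ defines a map $\omega\mapsto\omega^{(i)}\in\Omega_i$. It has finite range, commutes with shifts, and creates no errors.

For a configuration in $\Omega_i$, call a block \emph{maximal} if it is maximal among blocks of level at most $k$. The maximal blocks partition $\Z^2$. By \eqref{recog}, a maximal $j$-block with $j<k$ lies within $2L_{j+1}$ of an error. By Lemma~\ref{mass}, the number of such blocks near an $i$-clean set of $m$ errors is at most
\begin{equation}\label{maximal}
CmN_j^2L_{j+1}^{-\alpha}.
\end{equation}

\begin{lemma}\label{count}
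There are at most $C^m$ insertions with $m$ errors at a given site of a given configuration, and they can be listed in time $C^m$. On a large torus $\Lambda$ whose side is a multiple of $\ell$, at most $C^m\exp(C|\Lambda|\ell^{2\varepsilon-2})$ configurations in $\Omega_i$ have $m$ errors.
\end{lemma}

\begin{proof}
Describe the error set by the squares of meshes $\ell_i,\ell_{i-1},\dots,\ell_0,1$ that it meets. After the first mesh, this takes at most
\[
Cm+Cm\sum_j2^{-j}(\ell_{j+1}/\ell_j)^2\le Cm
\]
bits. Next list the maximal blocks with their tiles. A $j$-block takes at most $CM_j$ bits. By \eqref{maximal} and \eqref{growth}, the levels $j<k$ take at most $Cm$ bits in all.

For an insertion, the $k$-blocks meeting $B(v,4\ell)$ take at most $CM_k^3\le C2^i\le Cm$ bits. Each description can be decoded and tested in time polynomial in $\ell$, and hence in $m$. On the torus, the first mesh and the $k$-blocks take at most $CM_k|\Lambda|/L_k^2\le C|\Lambda|\ell^{2\varepsilon-2}$ bits.
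\end{proof}

\section{Free energies of blocks}\label{s:rg}

Let $\varphi_*$ be $-\beta$ times the number of mismatches between the origin and its right and upper neighbours. This is the potential of an element of $\cV(A)$. We study $\varphi=\varphi_*+\varphi_J$ for $J\in\C^n$ with $|J|<1$. Tori will have side $L_K$ with $K$ large. On a torus, $H(\omega)$ denotes the number of mismatches, so that $|E(\omega)|\le H(\omega)\le2|E(\omega)|$.

\subsection{Effective interactions}
Number all steps $a=1,2,\dots$ in order. The \emph{mesh} $b_a$ is $\ell_i$ for the island step $i$, and $L_k$ for the register step of level $k$. Then $b_{a+1}\ge Qb_a$. Also $a\le2i+2$ for the island step $i$, and $a^2q_k\le\sqrt{M_k}$ for every step of level $k$.

Step $a$ will produce \emph{terms} $\psi_X(\omega)$, indexed by the animals $X$ of all grids of mesh $b_a$ and defined on the image of the step. They will be translation-covariant, depend only on $\omega|_X$, be holomorphic in $J$ and real for real $J$, and satisfy
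\begin{equation}\label{terms}
|\psi_X|\le b_a^{-2}e^{-\kappa a^2|X|}\times
\begin{cases}
e^{-\beta2^i/4}&\text{for the island step }i,\\
e^{-\kappa\sqrt{M_k}\,|X|}&\text{for the register step of level }k.
\end{cases}
\end{equation}
The \emph{size} of $X$ is the longer side of its bounding rectangle, and its \emph{anchor} is the lower left corner of that rectangle. Animals that wind around a torus have infinite size.

For $m\ge1$, the bound \eqref{terms} implies that
\begin{equation}\label{tail}
\text{the terms of size greater than $L_m$ have total modulus at most $e^{-\kappa\sqrt{M_m}/2}$ per site.}
\end{equation}
For steps of level less than $m$, this holds because $|X|\ge M_{m-1}$. For the others, use the last factor in \eqref{terms}.

For $m\ge2$, let $f_m$ be the sum of the terms anchored at $0$ with size in $(L_{m-1},L_m]$. Let $f_1$ be $\varphi_J$ plus the terms anchored at $0$ with size at most $L_1$. For $k\ge4$, let $e_k(\tau)$ be the sum of $f_{k-3}$ over a canonical $k$-block of type $\tau$, as in Lemma~\ref{balance}. Put $e_k=0$ for $k<4$. Every type occurs in an array as in that lemma: use bulk positions in a corner cell. Such an array can be extended arbitrarily and subjected to the relevant steps without changing its central part, so $e_k$ is well defined. By \eqref{tail},
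\begin{equation}\label{zeta}
|e_k(\tau)|\le\zeta_k:=\exp\bigl(-\kappa M_k^{1/4}\bigr)\qquad(k\ge5).
\end{equation}

Put $G_0=0$. For a $k$-register $\rho$, let $W_k(\rho)$ be the sum of $G_{k-1}$ over the types that $\rho$ gives to the $N_{k-1}^2$ children. Define
\begin{equation}\label{G}
u_k(\tau)=\log\sum_{\rho\in\cR_k(\tau)}e^{W_k(\rho)-W_k(\rho_\tau)},\qquad
G_k(\tau)=W_k(\rho_\tau)+u_k(\tau)+e_k(\tau),
\end{equation}
with $u_k=0$ when there is only one register. Thus $G_k(\tau)$ is the sum of $u_j+e_j$ over a canonical block of type $\tau$ and all its descendants. Write
\[
g_k(\tau)=G_k(\tau)-G_k(o_k),\qquad\bar g_k=G_k(o_k)/L_k^2.
\]
These quantities involve only terms of steps of level less than $k$. Consider the following hypothesis on a domain $D$ of parameters $J$.
\begin{enumerate}
\item[$(H_k)$] For $j\le k$ and $\tau\in\Theta_j$, the logarithm $u_j(\tau)$ has a holomorphic branch on $D$, real at real points, with $|u_j(\tau)|\le3q_j$. Moreover, $|g_j(\tau)|\le1/10$ on $D$.
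\end{enumerate}

\begin{lemma}\label{flat}
Assume $(H_k)$, and let $\omega\in\Omega_i$ with $\ell_i$ of level $k$. Let $V$ be a torus, or a square bordered by $k$-blocks such that $E(\omega)\cap V$ is $i$-clean and no error is within $4L_k$ of the boundary. Let $\Phi_V$ be the sum of $\sum_{m\le k-3}f_m$ over the sites of $V$, plus the sum of $u_j$ over the $j$-blocks in $V$ for all $j\le k$. Then
\[
\bigl|\Phi_V-\bar g_k|V|\bigr|\le C|E(\omega)\cap V|+C|V|/L_k^2.
\]
\end{lemma}

\begin{proof}
Write $E=E(\omega)\cap V$. By \eqref{recog} and Lemma~\ref{balance}, the sum of $f_m$ over $V$ differs from the sum of $e_{m+3}$ over the $(m+3)$-blocks by at most $C\|f_m\|_\infty L_{m+3}^2|E|$. By \eqref{tail}, these bounds add up to at most $C|E|$. Up to this error, $\Phi_V$ is the sum of $G_j$ over the maximal blocks.

By $(H_k)$ and \eqref{G}, we have $|\bar g_j-\bar g_{j-1}|\le C/L_{j-1}^2$. Hence $|G_j(\tau)-\bar g_kL_j^2|\le C$ for all $j\le k$ and all $\tau$. There are at most $|V|/L_k^2$ maximal blocks of level $k$. By \eqref{maximal}, there are at most $C|E|$ others.
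\end{proof}

\begin{prop}\label{RG}
Suppose that the terms of the steps of level less than $k$ have been constructed and that $(H_k)$ holds on $D$. Then the steps of level $k$ have terms on $D$ with the stated properties, and the following identity persists. After any step, the total weight of the preimages in $A^\Lambda$ of a configuration $\eta$ in the image is
\[
\exp\bigl(-\beta H(\eta)+\Phi(\eta)\bigr).
\]
Here $\Phi$ is the sum of $\varphi_J$ over $\Lambda$, of all terms produced so far, and of $u_j$ over the $j$-blocks for each register step $j$ performed so far.
\end{prop}

\begin{proof}
Consider step $a$, and let $\Phi$ be the function before it. We must expand the logarithm of
\[
\mathcal Z=\sum_{\omega\mapsto\eta}\exp\bigl(-\beta H(\omega)+\beta H(\eta)+\Phi(\omega)-\Phi(\eta)\bigr),
\]
where the sum is over preimages under this one step. Fix a grid of mesh $b_a$. For a term of an earlier step $a'$, let $\widehat X$ be the set of grid squares within distance $b_a$ of $X$. Since $X$ is connected,
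\begin{equation}\label{hull}
|\widehat X|\le c_1(1+|X|b_{a'}/b_a).
\end{equation}
Write $\Delta\psi_X=\psi_X(\omega)-\psi_X(\eta)$.

\smallskip
\emph{The island step $i$.} Put $\ell=\ell_i$, and call a term \emph{long} if its size exceeds $\ell$. Let $w(\gamma)$ be the exponential of the change of $-\beta H+\Phi$ under one insertion $\gamma$, with the long terms omitted.

Apply Lemma~\ref{flat} before and after the insertion, with the square $V$ from the proof of Lemma~\ref{repair}. Here $|V|/L_k^2\le M_k^2\le C|\gamma|$. The other contributions to $w(\gamma)$ from $\Phi$ are at most $C$, by \eqref{tail} if $k\ge4$ and trivially otherwise. Therefore
\begin{equation}\label{peierls}
|w(\gamma)|\le e^{-(\beta-C)|\gamma|}\le e^{-3\beta|\gamma|/4}.
\end{equation}
Only long terms can meet two of the modified balls, so
\begin{equation}\label{Zisland}
\mathcal Z=\sum_\Gamma\ \prod_{\gamma\in\Gamma}w(\gamma)\prod_{X\text{ long}}\bigl(1+(e^{\Delta\psi_X}-1)\bigr).
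\end{equation}

Let $\widehat\gamma$ be the set of squares within $200\ell$ of the first point of $\gamma$. Expand the last product, and split the union of the sets $\widehat\gamma$ and $\widehat X$ that occur into components. This writes $\mathcal Z$ in the form of Lemma~\ref{KP}, with $z(S)$ depending only on $\eta|_S$. Each non-zero contribution to $z(S)$ contains an insertion.

A long term has $|X|\ge\ell/b_{a'}\ge Q^{a-a'}$. By \eqref{hull}, $a'^2|X|/2\ge3a^2|\widehat X|$ for large $Q$. Thus $|e^{\Delta\psi_X}-1|$ is at most $e^{-3\kappa a^2|\widehat X|}$ times the residual factor $4b_{a'}^{-2}e^{-\kappa a'^2|X|/2}$. At most $4b_{a'}^2|X|^2$ translates of $X$ meet a given square. So the residual factors of the long terms meeting a square add up to at most $1/2$.

Similarly, $|w(\gamma)|$ is at most $e^{-\beta2^i/4}e^{-3\kappa a^2|\widehat\gamma|}$ times the residual factor $e^{-\beta|\gamma|/4}$. By Lemma~\ref{count} and \eqref{scales}, these add up to at most $1/2$ per square. Hence
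\[
|z(S)|\le e^{-\beta2^i/4}e^{-(3\kappa a^2-1)|S|}.
\]
Apply Lemma~\ref{KP} and average over the $b_a^2$ grids. This gives \eqref{terms}.

\smallskip
\emph{The register step of level $k$.} A preimage of $\eta$ is an independent choice of $\rho_B\in\cR_k(\tau_B)$ for each $k$-block $B$, with canonical children. Now call a term long if its size exceeds $L_{k-4}$.

The rim has thickness two and does not change. Apply Lemma~\ref{balance} to all children except those in the outermost layer. It shows that $\Phi$ without its long terms changes by exactly $\sum_B(W_k(\rho_B)-W_k(\rho_{\tau_B}))$. Thus
\begin{equation}\label{Zreg}
\mathcal Z=\prod_Be^{u_k(\tau_B)}\cdot\mathbb E\prod_{X\text{ long}}\bigl(1+(e^{\Delta\psi_X}-1)\bigr).
\end{equation}
Here $\mathbb E$ refers to a product of complex measures of mass one, one for each block. By $(H_k)$, each has total variation at most $e^{Cq_k}$.

A long term from a step of level at most $k-5$ has $|X|\ge M_{k-5}$. Any other long term comes from an island step with $\beta2^i/4\ge\kappa M_{k-5}$, since register steps are ten levels apart. In both cases
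\[
|\psi_X|\le e^{-\kappa(|X|+M_{k-5})/2}.
\]
By \eqref{hull}, $|\widehat X|\le c_1(|X|+M_{k-5})/M_{k-5}$. So the square root of the displayed bound is at most $e^{-4\kappa\sqrt{M_k}|\widehat X|}$. The sum of these square roots over the long terms meeting a square is at most $1/4$.

Expand as before. Different components involve different blocks, and a component $S$ involves at most $|S|$ of them. Hence $|z(S)|\le e^{-3\kappa\sqrt{M_k}|S|}$. Lemma~\ref{KP} and averaging over grids again give \eqref{terms}.
\end{proof}

\subsection{Computing the free energies}

\begin{lemma}\label{algo}
Suppose that $(H_k)$ holds on $D$. Given the scheme up to level $k$ and an oracle for $J\in D$, one can compute any $e_j(\tau)$, $j\le k$, with error at most $e^{-\lambda}$ in time $C_\beta e^{C\lambda/\kappa}$. Here $C_\beta$ may depend on $\beta$, but not on $j,k,\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large. By \eqref{zeta}, the answer $0$ suffices unless $L_j\le\lambda^C$. In that case the blocks can be constructed in time $\lambda^C$, and it remains to compute terms. By \eqref{terms}, only steps of mesh at most $\lambda^C$ matter up to precision $e^{-2\lambda}$. There are at most $C\log\lambda$ of them.

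For $x\le2\lambda$, let $t_a(x)$ be the time needed to list the terms of steps $1,\dots,a$ anchored at a given site of a given configuration, with \emph{total} error at most $e^{-x}$. Put $s=4\lambda/(\kappa a^2)$. At step $a$, only animals with $|S|\le s$ matter, and there are at most $e^{Cs}$ of them. In the notation of Lemma~\ref{KP}, M\"obius inversion gives
\[
\psi(S)=\sum_{V\subseteq S}(-1)^{|S\setminus V|}\log\mathcal Z(V).
\]
Adding one square to $V$ changes $\log\mathcal Z(V)$ by less than $1$. This determines the branches, and it suffices to compute each $\mathcal Z(V)$ with error $e^{-x-Cs-C}$.

For an island step, $\mathcal Z(V)$ is the sum \eqref{Zisland} restricted to $\widehat\gamma,\widehat X\subseteq V$. There are at most $e^{Cs}C^m$ families $\Gamma$ with $m$ errors, and they can be listed in comparable time. By \eqref{peierls}, each contributes at most $e^{s-\beta m/2}$. To evaluate its contribution we need the earlier terms, on $\eta$ and on $\eta^\Gamma$, at $\lambda^C$ sites. We also need the $u_j$ up to the level $k'$ of the step. Direct summation in \eqref{G} gives them from $\lambda^C$ further lists of earlier terms, at the cost of a factor $e^{Cq_{k'}}\le C^m$ in time and precision. So it suffices to have all these lists with error $e^{-x'+\beta m/4}$, where
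\[
x'=x+Cs+C\log\lambda.
\]
Families with $\beta m/4>x'$ can be dropped.

For a register step of level $k'$, only animals with $|S|\le4\lambda/(\kappa\sqrt{M_{k'}})$ matter, so that $q_{k'}|S|\le s$. Direct summation in \eqref{G} and \eqref{Zreg} then needs $\lambda^Ce^{Cs}$ earlier lists with error $e^{-x'}$. In both cases,
\[
t_a(x)\le\lambda^Ce^{Cs}\sum_{0\le m\le4x'/\beta}C^m\,t_{a-1}(x'-\beta m/4).
\]

Since $\sum a^{-2}<\infty$, the increments $x'-x$ add up to at most $C\lambda/\kappa+C\log^2\lambda$. Starting from $x=\lambda+C\log\lambda$, we therefore stay below $2\lambda$. Also $\sum_mC^me^{-\beta m/(4\kappa)}\le2$. Induction on $a$ now gives
\[
t_a(x)\le C_\beta\exp\bigl(x/\kappa+C\lambda/\kappa+C\log^2\lambda\bigr),
\]
which proves the lemma.
\end{proof}

\section{Cancellation of free energy differences}\label{s:tune}

\subsection{The scheme}
Fix a non-empty effectively closed set $\Pi$. Let $\mathcal T_d$ be the set of binary words of length $d$ with no prefix among the forbidden words enumerated in $d$ steps. It is non-empty and computable in time $2^{O(d)}$. Deleting the last letter maps $\mathcal T_d$ into $\mathcal T_{d-1}$; denote this map by $w\mapsto w^-$.

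For $10d\le k<10d+10$, the set $\Theta_k$ consists of the \emph{words} $w\in\mathcal T_d$ and the \emph{coins} $c_i^0,c_i^1$ for $i\in I$. The set $I\subseteq\{1,\dots,n\}$ is initially empty and may grow with $d$. The default type is the lexicographically least word.

If $10\nmid k$, a word $w$ has the single register with bulk type $w$ and empty special list. A coin $c$ has the single register with bulk type $o_{k-1}$ and special list $(c)$, which we call its \emph{plain} register. Fillers are $0$ unless specified. There is only one type at each level below $10$, so $(H_9)$ holds for $|J|<1$.

The registers of level $k=10d$ are produced by \emph{stage $d$}. For $w\in\mathcal T_{d-1}$, let $r_w$ be $g_{k-1}(w)$ times the number of bulk positions of level $k-1$. For $i\in I$, define the \emph{bias}
\[
y_i=\operatorname{lgs}\bigl(g_{k-1}(c_i^1)-g_{k-1}(c_i^0)\bigr),\qquad\operatorname{lgs}(x)=e^x/(1+e^x).
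\]
Let $\Psi(J)$ be the vector with coordinates $y_i(J)$ for $i\in I$ and $J_i$ for $i\notin I$. The stage starts with a domain $D$, a rational $\sigma\le1/100$, and a rational cube $K\subseteq\R^n$ of side between $\sigma$ and $1$. They satisfy:
\begin{enumerate}
\item[(S1)] $(H_{k-1})$ holds on $D$, and $|r_w|\le2/L_k$ on $D$ for all $w$.
\item[(S2)] $\Psi\colon D\to K^\sigma$ is biholomorphic and commutes with complex conjugation.
\end{enumerate}
For $d=1$, take $K=[-1/2,1/2]^n$, $\sigma=1/100$, and $D=K^\sigma$. Put
\[
F_w=r_w\circ\Psi^{-1},\quad\delta=L_{k+10}^{-3},\quad\theta=\delta^2/(800n),\quad\lambda=\lceil\log_2(C/(\theta\sigma))\rceil.
\]

The stage first tests the derivatives $\partial_iF_w$, $i\notin I$, on the real part of $K^{\sigma/2}$. Cover this set by cubes of side at most $\sigma/10$. On each, approximate the derivatives within $\theta/10$ by Taylor polynomials of degree $\lambda$, and evaluate these on a grid of mesh $\sigma/(C\lambda^2)$. By Markov's inequality, this either finds a rational point where some $|\partial_iF_w|\ge\theta$, or certifies that all these derivatives are at most $4\theta$.

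There are three outcomes. Each gives a cube $K_+$, a rational $\sigma_+$, and a biholomorphism $\Psi'\colon D'\to K_+^{2\sigma_+}$, where $D'\subseteq\Psi^{-1}(K^{3\sigma/4})$.

\smallskip
\emph{Success: all the derivatives are at most $4\theta$.} Let $\widetilde F_w$ be $F_w$ with the coordinates outside $I$ frozen at the centre of $K$. Then $|F_w-\widetilde F_w|\le8n\theta$ at real points of $K^{\sigma/2}$. For $x\in K^{\sigma/100}$, apply the two-constants theorem to
\[
t\mapsto(F_w-\widetilde F_w)(\operatorname{Re}x+t\operatorname{Im}x)
\]
on the upper half of the disc $|t|<40$. It gives $|F_w-\widetilde F_w|\le(8n\theta)^{1/2}=\delta/10$ at $x$.

Apply Lemma~\ref{approx} to $e^{-\widetilde F_w}-1$, as a function of the coordinates in $I$. (If $I$ is empty, just round this constant.) We obtain $N$ and $N'$, which are the same for all $w$, together with integers $m_w(v)$ and polynomials $R_w$ such that
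\begin{equation}\label{cancel}
|r_w+\log R_w(y)|\le\delta/4\quad\text{on }D'=\Psi^{-1}(K^{2\sigma_+}),\qquad\sigma_+=\sigma/(C\lambda).
\end{equation}
Keep $\Psi'=\Psi$ and $K_+=K$.

A \emph{toss} is a list with $N$ entries for each $i\in I$, each equal to $c_i^0$ or $c_i^1$. Let $v_i$ be the number of entries $c_i^1$. The registers are as follows.
\begin{itemize}
\item A word $w\in\mathcal T_d$ has bulk type $w^-$, any toss as special list, and any filler in $[0,m_{w^-}(v))$.
\item A coin $c$ has bulk type $o_{k-1}$, any toss followed by $c$ as special list, and any filler in $[0,2^{N'})$.
\end{itemize}
The distinguished registers have $v=0$ and filler $0$. Put
\[
\Xi=N'\log2+N_{k-1}^2G_{k-1}(o_{k-1})+N\sum_{i\in I}\log\bigl(e^{g_{k-1}(c_i^0)}+e^{g_{k-1}(c_i^1)}\bigr).
\]
With principal logarithms, \eqref{G} becomes
\begin{equation}\label{explicit}
G_k(w)=\Xi+r_{w^-}+\log R_{w^-}(y)+e_k(w),\qquad G_k(c)=\Xi+g_{k-1}(c)+e_k(c).
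\end{equation}

\smallskip
\emph{Restart: $|\partial_iF_w(x)|\ge\theta$ for some $i\notin I$, some $w$, and some real $x$.} Add $i$ to $I$. Give the new coins $c_i^0$ and $c_i^1$ single registers, with bulk types $o_{k-1}$ and $w$ respectively and empty special lists. Old coins get their plain registers. Every word gets the single register with bulk type $o_{k-1}$ and empty special list.

Let $\Psi'$ be $\Psi$ with its $i$-th coordinate replaced by $\operatorname{lgs}(r_w)$. The map $\Psi'\circ\Psi^{-1}$ changes only that coordinate. Its derivative in that coordinate at $x$ has modulus at least $\theta/5$, and its second derivatives near $x$ are at most $C\sigma^{-2}$. The inverse function theorem gives $D'$ and a rational cube $K_+$ of side $\sigma_+=(\theta\sigma)^C$.

\smallskip
\emph{Abort.} The computation of the stage, described in Lemma~\ref{success} below, is given the outputs of the earlier stages and is allowed $q_k$ steps. If it does not finish, or if its registers do not fit in $q_k$ bits, the stage is aborted. Then words and old coins get the same registers as in a restart, no coin is added, $\Psi'=\Psi$, $K_+=K$, and $\sigma_+=\sigma/4$.

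\smallskip
Because of the time limit, this defines a scheme in the sense of Section~\ref{s:tiles} whatever the computations return. So the tiles exist, and we can analyse the stages by induction without circularity.

\subsection{Analysis of the stages}

\begin{lemma}\label{invariants}
The domains can be chosen so that {\rm(S1)} and {\rm(S2)} hold at every stage, with $\sigma\ge L_k^{-C}$.
\end{lemma}

\begin{proof}
There are at most $n$ restarts. At a restart, $\log(1/\sigma)$ becomes $C\log(1/(\theta\sigma))$. At any other stage it grows by at most $\log(C\lambda)$. Since $\log(1/\theta)\le C\log L_k$ and $\log L_k$ grows geometrically, the lower bound on $\sigma$ follows.

We now work on $D'$. In each outcome $|u_k|\le3q_k$. For words, $|g_k(w)|\le\delta$. In a success this follows from \eqref{cancel}, \eqref{explicit}, and \eqref{zeta}; otherwise all words have the same register. At each of the next nine levels,
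\[
|g_j(w)|\le N_{j-1}^2|g_{j-1}(w)|+2\zeta_j.
\]
So these quantities stay below $1/10$, and the next stage has $|r_w|\le2\delta L_{k+10}^2=2/L_{k+10}$.

A coin created at level $k$ has $|g_k(c)|\le2/L_k+2\zeta_k$. Afterwards $g_j(c)$ changes by at most $2\zeta_j$ at level $j$, and by an additional $L_{j+10}^{-3}$ at a success. Hence it stays below $1/10$. Applying Proposition~\ref{RG} one level at a time, we get $(H_{k+9})$ on $D'$. This proves (S1).

The two coins of a pair are treated alike. Thus $g_j(c_i^1)-g_j(c_i^0)$ changes by at most $2\zeta_j$ at every level, and for a new pair it starts within $2\zeta_k$ of $r_w$. The map $\Psi_+$ of the next stage therefore satisfies
\begin{equation}\label{drift}
|\Psi_+-\Psi'|\le30\zeta_k\quad\text{on }D'.
\end{equation}
This is far smaller than $\sigma_+/C$. By Cauchy estimates and the contraction principle, $\Psi_+$ maps $D_+=D'\cap\Psi_+^{-1}(K_+^{\sigma_+})$ biholomorphically onto $K_+^{\sigma_+}$. All the maps commute with conjugation. This proves (S2).
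\end{proof}

\begin{lemma}\label{success}
There is $d_0$ such that every stage $d\ge d_0$ succeeds. Moreover, there is a non-empty open set $U_0\subseteq\R^n$ contained in the domains of all stages.
\end{lemma}

\begin{proof}
After the last restart, $\log(1/\sigma)$ grows by $O(d)$ at stage $d$, because $\lambda\le C\log L_k=e^{O(d)}$. Since $\log L_k$ is exponential in $d$,
\[
\lambda/\sigma=e^{O(d^2)}=L_k^{o(1)}.
\]
Hence the test and Lemma~\ref{approx} take time $L_k^{o(1)}$, apart from $L_k^{o(1)}$ evaluations of the $F_w$ to precision $L_k^{-C}$. The registers, and the outputs of all earlier stages, have length $L_k^{o(1)}$.

To evaluate $g_j$, $j<k$, at a given $J$, use Lemma~\ref{algo} and the recursion \eqref{G}, in the form \eqref{explicit} at successful stages. The polynomials $R_w$ are evaluated exactly at rational approximations of the biases. Errors are multiplied by at most $CN_{j-1}^2$ at level $j$. By Cauchy estimates and \eqref{cancel}, a successful stage $e$ multiplies them by a further factor of at most $L_{10e}^C$. The product of all these factors is at most $L_k^C$. So one evaluation to precision $L_k^{-C}$ takes time $L_k^{C/\kappa+o(1)}$.

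To evaluate $\Psi^{-1}$, undo the changes of coordinates $\Psi\to\Psi'\to\Psi_+$ of the earlier stages. Each is inverted by at most $C\lambda$ iterations of the contraction that proved its invertibility. An iteration calls the preceding inverse and evaluates some $g_j$. The recursion has depth at most $2d$, so it makes $(C\lambda)^{2d}=L_k^{o(1)}$ calls. Stage $e$ again costs a factor of at most $L_{10e}^C$ in precision, and all points stay at distance at least $L_k^{-C}$ from the boundaries of the domains.

The whole stage therefore takes time $L_k^{C/\kappa+o(1)}$. By \eqref{growth}, $q_k\ge L_k^{\varepsilon^2/5}$ for large $k$, while $C/\kappa<\varepsilon^2/5$. So late stages are not aborted, and they succeed.

Finally, take a stage after the last restart. The cube $K$ never changes again. By \eqref{drift}, all later changes of $\Psi$ add up to less than $\sigma/10$. Let $U_0$ be the preimage under $\Psi$ of the real open cube concentric with $K$ and of half its side. By induction, each $J\in U_0$ lies in every later domain and is mapped into $K$.
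\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

Fix $J\in U_0$ and $\varphi=\varphi_*+\varphi_J$. By Section~\ref{s:tune}, Proposition~\ref{RG} applies to all steps. The \emph{deficit} of an invariant measure $\mu$ is $P(\varphi)-h(\mu)-\int\varphi\,d\mu$.

Let $i(d)$ be the index of the first scale of level $10d$. Let $w_d(\omega)$ be the type of the $10d$-block of $\omega^{(i(d))}$ containing the origin, or a dummy symbol if there is no such block. This is a locally constant function of $\omega$, computable uniformly in $d$ and independent of $J$.

\begin{lemma}\label{final}
There are numbers $\Delta_i=C\ell_i^{2\varepsilon-2}$ with the following properties for $d\ge d_0$.
\begin{enumerate}
\item[(i)] Let $\mu$ have deficit at most $2\Delta_{i(d+1)}$. With $\mu$-probability at least $1-C2^{-d}$, the type $w_d$ is a word, and $w_d=w_{d+1}^-$ if $w_{d+1}$ is a word.
\item[(ii)] For each $z\in\Pi$, some invariant measure $\mu_d$ of deficit at most $2\Delta_{i(d)}$ satisfies $\mu_d(w_d=z|_d)\ge1-C2^{-d}$.
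\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_i$ have level $k$. By Proposition~\ref{RG}, Lemma~\ref{flat}, and \eqref{tail}, each $\eta\in\Omega_i$ on a large torus satisfies
\begin{equation}\label{fibre}
\Bigl|\log Z\bigl(\{\omega:\omega^{(i)}=\eta\}\bigr)+\beta H(\eta)-\bar g_k|\Lambda|\Bigr|\le C|E(\eta)|+C|\Lambda|/L_k^2.
\end{equation}
Let $\chi_i$ be the indicator of the event $0\in E(\omega^{(i)})$. It is locally constant. Sum \eqref{fibre} over $\eta$ with the extra weight $e^{|E(\eta)|}$. Lemma~\ref{count} and (P1) give
\begin{equation}\label{upper}
P(\varphi)\le P(\varphi+\chi_i)\le\bar g_k+\Delta_i.
\end{equation}

For the reverse bound, fix $z\in\Pi$. Fill the torus of side $L_{10e}$ with a canonical $10e$-block of type $z|_e$, and let $\eta$ be its image in $\Omega_i$. As $e\to\infty$, this configuration has $o(|\Lambda|)$ errors and differs from the block at $o(|\Lambda|)$ sites. By \eqref{fibre} and (P2), its preimages yield an invariant measure $\mu$ with
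\begin{equation}\label{lower}
P(\varphi)\ge h(\mu)+\int\varphi\,d\mu\ge\bar g_k-\Delta_i.
\end{equation}
So $\mu$ has deficit at most $2\Delta_i$.

At most a proportion $9/N_j$ of the positions of level $j$ are not bulk positions. Hence all but a proportion $C2^{-d}$ of the descendants of level $10d$ are reached through bulk positions only. Since the stages after $d$ succeed, these descendants have type $z|_d$. Taking $i=i(d)$ proves (ii).

Now let $\mu$ be as in (i), and let $j\le i(d+1)$. By \eqref{upper} and \eqref{lower},
\[
\int\chi_j\,d\mu\le P(\varphi+\chi_j)-h(\mu)-\int\varphi\,d\mu\le4\Delta_j.
\]
If $\omega^{(j)}$ has an error in $B(0,10\ell_j)$, then by Lemma~\ref{mass} it has at least $2^j$ errors in $B(0,11\ell_j)$. This has probability at most $C\ell_j^22^{-j}\Delta_j\le C\ell_j^{-\alpha/2}$. So, outside an event of probability $C2^{-d}$, it happens for no $j$ with $i(d)\le j\le i(d+1)$.

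In that case the origin lies in a $10d$-block of $\omega^{(i(d))}$, which is unchanged by the island steps before the next register step. It also lies in a $(10d+10)$-block $B$ of type $w_{d+1}$ at the time of that register step. By invariance, given that such a block exists, the location of the origin in it is uniform. So, outside another event of probability $C2^{-d}$, the $10d$-block is reached from $B$ through bulk positions only.

Then $w_d$ is the bulk type of a register in $\cR_{10d+10}(w_{d+1})$. This is always a word. It equals $w_{d+1}^-$ when $w_{d+1}$ is a word, because stage $d+1$ succeeds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $U$ be the translate of $U_0$ by the interaction of $\varphi_*$. If the $w_d(\omega)$ are eventually words that extend one another, let $\pi(\omega)$ be their limit, which lies in $\Pi$. Otherwise let $\pi(\omega)$ be the zero sequence.

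An equilibrium state $\mu$ has deficit $0$. By Lemma~\ref{final}(i) and the Borel--Cantelli lemma, $\pi\in\Pi$ almost surely, and
\[
\mu(\pi|_d\ne w_d)\le C2^{-d}\qquad(d\ge d_0).
\]
The law of $w_d$ is computable from $\mu$, uniformly in $d$. Hence so is $\pi_*\mu$. This proves (i).

Let $z\in\Pi$, and take the measures $\mu_e$ of Lemma~\ref{final}(ii). Applying Lemma~\ref{final}(i) to $\mu_e$ for the indices $d,\dots,e-1$, we get
\[
\mu_e(w_d=z|_d)\ge1-C2^{-d}\qquad(d_0\le d\le e).
\]
These events are clopen, so a limit $\mu$ of the $\mu_e$ satisfies the same bound for all $d\ge d_0$. Thus $\pi=z$ holds $\mu$-almost surely. By upper semicontinuity of entropy, $\mu$ is an equilibrium state. Almost every ergodic component of $\mu$ satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Take two disjoint computably enumerable sets that no computable set separates. Let $\Pi$ consist of the characteristic sequences of the sets that separate them. It is non-empty and effectively closed, and it has no computable point. Hence it has no isolated point and has the cardinality of the continuum. Theorem~\ref{main}(ii) gives Theorem~\ref{A}.

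From an equilibrium state $\mu$ we can compute $\pi_*\mu$. By searching for nested cylinders of positive measure, we can then compute a point of its support, and hence a point of $\Pi$. So $\mu$ is not computable. If $\mu$ is computable from $J$, then the binary digits of $J$ compute a point of $\Pi$. By a theorem of Jockusch and Soare \cite{JS72}, the oracles that compute a separating set of such a pair form a null set. This proves Theorem~\ref{B}.
\end{proof}

\begin{thebibliography}{BHLZ}

\bibitem[BHLZ]{BHLZ} I.~Binder, Q.~He, Z.~Li, and Y.~Zhang, \emph{On computability of equilibrium states}, arXiv preprint, November 2023.

\bibitem[BGR12]{BGR12} M.~Braverman, A.~Grigo, and C.~Rojas, \emph{Noise vs computational intractability in dynamics}, Proc. ITCS 2012, 128--141.

\bibitem[BK88]{BK88} J.~Bricmont and A.~Kupiainen, \emph{Phase transition in the 3d random field Ising model}, Comm. Math. Phys. 116 (1988), 539--572.

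\bibitem[CKQ25]{CKQ25} J.-R.~Chazottes, T.~Kucherenko, and A.~Quas, \emph{Freezing phase transitions for lattice systems and higher-dimensional subshifts}, arXiv:2504.20881.

\bibitem[DRS12]{DRS12} B.~Durand, A.~Romashchenko, and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem[Ga01]{Ga01} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001), 45--267.

\bibitem[GHR11]{GHR11} S.~Galatolo, M.~Hoyrup, and C.~Rojas, \emph{Dynamics and abstract computability: computing invariant measures}, Discrete Contin. Dyn. Syst. 29 (2011), 193--212.

\bibitem[GM67]{GM67} G.~Gallavotti and S.~Miracle-Sol\'e, \emph{Statistical mechanics of lattice systems}, Comm. Math. Phys. 5 (1967), 317--323.

\bibitem[GH26]{GH26} L.~Gayral and M.~Hoyrup, \emph{Computable ergodic optimisation}, arXiv:2607.11404.

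\bibitem[GST23]{GST23} L.~Gayral, M.~Sablik, and S.~Taati, \emph{Characterisation of the set of ground states of uniformly chaotic finite-range lattice models}, arXiv preprint, 2023.

\bibitem[He26]{He26} C.~E.~Hedges, \emph{Computing freezing potentials from prescribed ergodic measures}, arXiv:2612.15809.

\bibitem[HPR20]{HPR20} T.~Helmuth, W.~Perkins, and G.~Regts, \emph{Algorithmic Pirogov--Sinai theory}, Probab. Theory Related Fields 176 (2020), 851--895.

\bibitem[Is79]{Is79} R.~B.~Israel, \emph{Convexity in the Theory of Lattice Gases}, Princeton Univ. Press, 1979.

\bibitem[IP84]{IP84} R.~B.~Israel and R.~R.~Phelps, \emph{Some convexity questions arising in statistical mechanics}, Math. Scand. 54 (1984), 133--156.

\bibitem[JS72]{JS72} C.~G.~Jockusch and R.~I.~Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. 173 (1972), 33--56.

\bibitem[KO94]{KO94} M.~S.~Keane and G.~L.~O'Brien, \emph{A Bernoulli factory}, ACM Trans. Model. Comput. Simul. 4 (1994), 213--219.

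\bibitem[KP86]{KP86} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem[Mi26]{Mi26} J.~Mi\k{e}kisz, \emph{Fluctuations of local patterns in non-periodic uniquely ergodic systems}, arXiv:2611.16685.

\bibitem[MT26]{MT26} J.~Mi\k{e}kisz and S.~Taati, \emph{Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions}, arXiv:2512.24436.

\bibitem[NP05]{NP05} \c{S}.~Nacu and Y.~Peres, \emph{Fast simulation of new coins from old}, Ann. Appl. Probab. 15 (2005), 93--115.

\bibitem[PS75]{PS75} S.~A.~Pirogov and Ya.~G.~Sinai, \emph{Phase diagrams of classical lattice systems}, Theoret. Math. Phys. 25 (1975), 1185--1192.

\bibitem[Ru78]{Ru78} D.~Ruelle, \emph{Thermodynamic Formalism}, Addison-Wesley, 1978.

\end{thebibliography}

\end{document}
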